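# The Kato square root problem without bounded geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kato square root estimate under a doubling condition and two Poincaré-type inequalities. No charts, frames or regularity theory for a reference Laplacian are needed. In particular, the estimate holds on every complete manifold with Ricci curvature bounded below, on every open set with Dirichlet conditions, for arbitrary magnetic and sectorial electric potentials, on doubling spaces with a Poincaré inequality, and on manifolds with cusps. For Neumann conditions it holds on John domains, but it fails on a bounded open subset of $\mathbb R^3$.

## 1. Introduction

Amann [Am] develops Sobolev, Besov and Bessel potential spaces on manifolds of bounded geometry, with a view to maximal regularity for parabolic equations. He reaches singular manifolds by a conformal change of metric, which leads to weighted spaces.

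For such applications one needs the Sobolev spaces to agree with the spaces generated by the operator. For $L=-\operatorname{div}A\nabla$ with bounded measurable complex coefficients, the basic instance is Kato's square root problem: is $\operatorname{dom}L^{1/2}$ the first-order Sobolev space? Equivalently, is that space the exact space of initial values for maximal $L^2$-regularity? We answer this question in settings where uniform charts do not exist.

### Previous results

On $\mathbb R^n$ the problem was solved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian [AHLMT]. For abstract sectorial forms the answer is negative [Mc].

*Manifolds.* Bandara and McIntosh [BM] treat bundles with generalised bounded geometry. Auscher, Morris and Rosén [AMR] assume a lower Ricci bound and a positive injectivity radius. Brocchi and Rosén [BR] treat locally cylindrical manifolds and prove the homogeneous estimate on products of $\mathbb R^k$ with a closed manifold. They note that homogeneous estimates, about which McIntosh had asked, were previously known only on $\mathbb R^n$ and on compact manifolds. These papers also prove first-order quadratic estimates, which we do not consider.

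*Domains.* After [AT, AKM], the most general result for mixed conditions is due to Bechtel, Egert and Haller-Dintelmann [BEH]. It requires an Ahlfors–David regular Dirichlet part and local uniformity near the Neumann part.

*Potentials.* Reverse Hölder and related classes are treated in [Ba, MT]. The Dirichlet case on arbitrary Euclidean open sets, with electric potentials, was announced in the preprint [BO]. To my knowledge that preprint was withdrawn, and the later papers [BEH, BHSTW] retain geometric hypotheses. Nothing from [BO] is used here.

### Results

Let $X$ be a separable metric space with a Borel measure $\mu$ that is finite and positive on balls. Write $\|f\|_U$ for the $L^2(U)$ norm, $f_U$ for the mean over $U$, and
$$[f]_{q,U}=\Big(\frac1{\mu(U)}\int_U|f|^q\,d\mu\Big)^{1/q}.$$
Let $E,F$ be separable complex Hilbert spaces, and let
$$D:V\subset L^2(X;E)\to L^2(X;F)$$
be a closed operator, not necessarily densely defined. Fix $r_0\in(0,\infty]$, $C_0\ge2$, $N\in\mathbb N$ and $q\in[1,2)$. Assume the following, where $B$ is any ball of radius $r<r_0$.

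- **(H1)** $\mu(2B)\le C_0\mu(B)$.
- **(H2)** For bounded real Lipschitz $\phi$ we have $\phi V\subset V$, and $[D,\phi]u=D(\phi u)-\phi Du$ satisfies $|[D,\phi]u|\le C_0\operatorname{Lip}(\phi)|u|$ a.e.
- **(H3)** $\|u\|\le C_0r\|Du\|$ if $u\in V$ vanishes outside $B$.
- **(H4)** There is a subspace $V_B\subset V$ of codimension at most $N$ on which $[u]_{2,B}\le C_0r[Du]_{q,C_0B}$.

Let $A(x)$ be a measurable field of operators on $F$ with
$$|A(x)|\le C_0,\qquad \operatorname{Re}\langle ADu,Du\rangle\ge C_0^{-1}\|Du\|^2\quad(u\in V).$$
Let $L$ be the m-sectorial operator in $H=\overline V$ associated with the form $\langle ADu,Dv\rangle$.

**Theorem 1.** *Under (H1)–(H4), $\operatorname{dom}L^{1/2}=V$ and*
$$\|L^{1/2}u\|+r_0^{-1}\|u\|\simeq\|Du\|+r_0^{-1}\|u\|.\tag{1}$$
*The constants depend only on $C_0,N,q$. If $r_0=\infty$, the estimate is homogeneous.*

**Theorem 2.** *In each of the following cases, $\operatorname{dom}L^{1/2}=V$ and (1) holds for all $A$ as above.*

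**(a) Arbitrary open sets.** *$\Omega\subset\mathbb R^n$ is open, $V=H^1_0(\Omega;\mathbb C^m)$, $D=\nabla$ and $r_0=\infty$.*

**(b) Ricci lower bounds.** *$M$ is a complete connected $n$-manifold with $\operatorname{Ric}\ge-k^2$, and $\Omega\subset M$ is open. A Hermitian bundle of rank $m$ over $\Omega$ carries a metric connection $\nabla$ and an endomorphism $W$, both with $L^2_{\rm loc}$ coefficients. $D$ is the closure of $u\mapsto(\nabla u,Wu)$ on smooth compactly supported sections, and $r_0=\min(1/k,\operatorname{diam}M)$.*

**(c) Metric spaces.** *$X$ is complete and doubling and supports a $(1,2)$-Poincaré inequality, and $\Omega\subset X$ is open. $D$ is Cheeger's differential on $W^{1,2}_0(\Omega)$, with uniformly equivalent inner product norms on the fibres, and $r_0=\operatorname{diam}X$.*

**(d) Neumann and mixed conditions.** *$\Omega\subset\mathbb R^n$ is open and $\Gamma\subset\partial\Omega$ is closed. For some $c\in(0,1)$, every $x\in\Omega$ is the initial point of a 1-Lipschitz curve $\gamma_x:[0,r_0)\to\mathbb R^n$ with $\operatorname{dist}(\gamma_x(t),\Gamma)\ge ct$. $D=\nabla$ on a closed subspace $V\subset H^1(\Omega;\mathbb C^m)$ that is stable under bounded Lipschitz multipliers and whose elements, extended by zero, lie in $H^1(\mathbb R^n\setminus\Gamma)$.*

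**(e) Cusps.** *$M$ is a connected Riemannian manifold, possibly with boundary, consisting of a compact part and finitely many ends $(0,1]\times Y$ with $Y$ compact and connected. On each end the metric is uniformly equivalent to $dt^2+R(t)^2g_Y$, with $R$ positive, nondecreasing and Lipschitz. $D=\nabla$ on a closed subspace of $H^1(M)$ that is stable under bounded Lipschitz multipliers, and $r_0$ is finite.*

*In (a) and (b) the constants depend only on $n$, $m$ and the ellipticity bounds.*

Part (b) needs no injectivity radius bound and no bound on the curvature of the bundle. It gives the homogeneous estimate on every complete noncompact manifold with $\operatorname{Ric}\ge0$. It also covers
$$-(\nabla-ia)\cdot A_0(\nabla-ia)+v$$
for every real $a\in L^2_{\rm loc}$ and every $v\in L^1_{\rm loc}$ with $|\arg v|\le\theta<\pi/2$: take $W=|v|^{1/2}$ and $A=\operatorname{diag}(A_0,e^{i\arg v})$.

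In (d), $\Gamma$ is the Neumann part, and nothing is assumed about the rest of the boundary. Taking $\Gamma=\partial\Omega$ covers the Neumann problem on bounded John domains. Part (e) includes the power and exponential cusps of [Am], in unweighted spaces.

For m-accretive $L$ one has $(H,\operatorname{dom}L)_{1/2,2}=\operatorname{dom}L^{1/2}$ [Ha]. The trace method and de Simon's theorem [dS] therefore give the following.

**Corollary.** *In all these cases, for $T<\infty$, the map $u\mapsto(u'+Lu,u(0))$ is an isomorphism*
$$H^1(0,T;H)\cap L^2(0,T;\operatorname{dom}L)\to L^2(0,T;H)\times V.$$

Unlike the Dirichlet problem, the Neumann problem does need a geometric hypothesis.

**Theorem 3.** *There are a bounded open set $\Omega\subset\mathbb R^3$, with infinitely many components, and a real $b\in L^\infty(\Omega)$ such that the Neumann operator $L=-\operatorname{div}(1+ib)\nabla$ satisfies $H^1(\Omega)\not\subset\operatorname{dom}L^{1/2}$.*

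### Method

The Euclidean proof reduces the problem to constant vector fields. We replace these by the infinite-dimensional space of all harmonic gradients. A variational argument controls finitely many regularisations of a given field. We then show that sufficiently many of them are linearly dependent, up to errors that are square summable over all locations and scales. A Cayley–Hamilton argument recovers the original field.

Testing on solutions is the local $T(b)$ idea of [AHLMT]. The use of a Bellman function with a parameter, followed by an identity for rational functions, is inspired by Culiuc and Treil [CT]. Counting harmonic functions by doubling and Poincaré inequalities goes back to Colding–Minicozzi [CM] and Cheeger [Ch]. Proposition 7 below is an estimate of Dorronsoro type; see Hyde [Hy] for harmonic approximation on RCD spaces.

## 2. A local $T(b)$ theorem on trees

Consider a finite tree with root $O$. Its nodes are labelled by measurable sets of finite positive measure, and the children of a node are pairwise disjoint subsets of it. Write $Q\preceq R$ if $Q$ is $R$ or a descendant of $R$, and write $\hat Q$ for the parent of $Q$.

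Suppose we are given closed subspaces $\mathcal H_Q\subset L^2(Q;F)$ with
$$1_Q\mathcal H_R\subset\mathcal H_Q\qquad(Q\preceq R).$$
Let $P_Q$ be the orthogonal projection onto $\mathcal H_Q$. Let $\gamma_Q=\gamma_QP_Q$ be operators from $L^2(X;F)$ into a Hilbert space, with $\|\gamma_Q\|\le C_1$.

Let $\operatorname{vol}_Q(v_1,\dots,v_p)$ be the square root of the Gram determinant in $L^2(Q;F)$. Fix an integer $p\ge2$. Call $Q\ne O$ *regular* if, for all $v_1,\dots,v_p\in\mathcal H_{\hat Q}$,
$$\operatorname{vol}_Q(v_1,\dots,v_p)\le(6\sqrt p)^{-p}\prod_{j=1}^p\max\big\{\|v_j\|_Q,\ \mu(Q)^{1/2}[v_j]_{q,\hat Q}\big\}.\tag{2}$$

**Theorem 4.** *Suppose that for every node $R$ and every $e\in\mathcal H_R$ there is $b\in L^2(R;F)$ with*
$$P_Rb=e,\qquad\|b\|^2+\sum_{Q\preceq R}\|\gamma_Qb\|^2\le C_1\|e\|^2.\tag{3}$$
*Then, for all $f\in L^2(X;F)$,*
$$\sum_{Q\ \rm regular}\|\gamma_Qf\|^2\le C(C_1,p,q)\|f\|_O^2.$$

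We begin with a scalar lemma. This is where $q<2$ is used.

**Lemma 5.** *For $g\in L^2(O)$, let $\mathcal D$ be the set of $Q\neq O$ with $[g]_{q,Q}\le\frac12[g]_{q,\hat Q}$. Then*
$$\sum_{Q\in\mathcal D}\mu(Q)[g]_{q,\hat Q}^2\le C_q\|g\|_O^2.$$

*Proof.* Put $w=|g|^q$, $\varphi(t)=t^{2/q}$ and
$$\psi(s,t)=\varphi(s)-\varphi(t)-\varphi'(t)(s-t)\ge0.$$
Let $\Delta(Q)=\int_Q\psi(w,w_Q)\,d\mu$. For a child $Q$ of $R$,
$$\int_Q\psi(w,w_R)\,d\mu=\Delta(Q)+\mu(Q)\psi(w_Q,w_R).$$
The sum of the left sides over the children of $R$ is at most $\Delta(R)$. Telescoping gives
$$\sum_{Q\ne O}\mu(Q)\psi(w_Q,w_{\hat Q})\le\Delta(O)\le\|g\|_O^2.$$
By strict convexity and homogeneity, $\psi(s,t)\ge c_q\varphi(t)$ for $0\le s\le t/2$. ∎

*Proof of Theorem 4.* Implicit constants depend on $C_1,p,q$. We may assume $C_1\ge1$ and $f=1_Of$.

**Step 1: a variational estimate.** For $s\in\{1,\dots,p\}$ and a node $R$, minimise
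$$\mathcal J_R^s(x,y)=s\|f-x\|_R^2+\|x-y\|_R^2+\sum_{Q\preceq R}\|\gamma_Qy\|^2$$
over $(x,y)\in\mathcal H_R\times L^2(R;F)$. The quadratic part is coercive, so there is a unique minimiser $(x_R^s,y_R^s)$. The minimum $J_R^s$ satisfies
$$0\le J_R^s\le s\|f\|_R^2,\qquad \mathcal J_R^s(x,y)\ge J_R^s+s\|x-x_R^s\|_R^2.$$
The restriction of the minimiser to a descendant is admissible there. Hence, for pairwise incomparable strict descendants $Q_i$ of $R$,
$$J_R^s\ge\|\gamma_Ry_R^s\|^2+\sum_i\big(J_{Q_i}^s+s\|x_R^s-x_{Q_i}^s\|_{Q_i}^2\big).\tag{4}$$
Taking the $Q_i$ to be the children and telescoping gives
$$\sum_R\|\gamma_Ry_R^s\|^2\le s\|f\|^2.\tag{5}$$

Define $T_R:\mathbb C^p\to\mathcal H_R$ by $T_Ra=\sum_sa_sx_R^s$. For such maps, let $\|T\|_Q$ be the Hilbert–Schmidt norm of $1_QT$. Let $\mathcal S$ be any set of nodes containing $O$, and let $Q^\sharp$ be the nearest strict ancestor of $Q$ in $\mathcal S$. Telescoping (4) along $\mathcal S$ gives
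$$\sum_{Q\in\mathcal S\setminus\{O\}}\|T_Q-T_{Q^\sharp}\|_Q^2\le p\|f\|^2.\tag{6}$$

To identify the minimisers, put
$$K_R=1+\sum_{Q\preceq R}\gamma_Q^*\gamma_Q\quad\text{on }L^2(R;F),\qquad G_R=P_RK_R^{-1}|_{\mathcal H_R}.$$
The Euler–Lagrange equations give $y_R^s=K_R^{-1}x_R^s$ and
$$x_R^s=s(s+1-G_R)^{-1}P_Rf,\qquad\gamma_Ry_R^s=\gamma_RG_Rx_R^s.\tag{7}$$
For $e,b$ as in (3),
$$\|e\|^4=|\langle b,e\rangle|^2\le\langle K_Rb,b\rangle\langle K_R^{-1}e,e\rangle\le C_1\|e\|^2\langle G_Re,e\rangle.$$
Thus $G_R$ is self-adjoint and $C_1^{-1}\le G_R\le1$. In particular $\|T_O\|_O^2\le p\|f\|^2$.

**Step 2: approximate linear dependence.** Let $\sigma_1(Q)\le\dots\le\sigma_p(Q)$ be the singular values of $T_Q$. We claim that
$$\sum_{Q\ \rm regular}\sigma_1(Q)^2\lesssim\|f\|^2.\tag{8}$$

For $1\le j\le p$, put
$$\Lambda_j(R)=\sum_{i\le j}\sigma_i(R)^2=\min_\Pi\|T_R\Pi\|_R^2,$$
where $\Pi$ ranges over the orthogonal projections of rank $j$ on $\mathbb C^p$. Choose a minimiser $\Pi_{j,R}$. Let $g_{j,R}$ be the pointwise Hilbert–Schmidt norm of $T_R\Pi_{j,R}$, so that $\|g_{j,R}\|_R^2=\Lambda_j(R)$.

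Set $\eta=(2p)^{-1}(3\sqrt p)^{-p}$. Define a set of nodes $\mathcal S_j$ from the top down, starting with $O\in\mathcal S_j$. Given $Q\ne O$, let $R$ be its nearest strict ancestor in $\mathcal S_j$. Put $Q$ in $\mathcal S_j$ unless both
$$\|T_Q-T_R\|_Q<\eta\|g_{j,R}\|_Q\quad\text{and}\quad\|g_{j,R}\|_Q^2<2\Lambda_j(Q).\tag{9}$$
Using $\Pi_{j,R}$ as a competitor at $Q$, we always have
$$\Lambda_j(Q)^{1/2}\le\|g_{j,R}\|_Q+\|T_Q-T_R\|_Q.\tag{10}$$
So if either inequality in (9) fails, then
$$\Lambda_j(Q)\le\tfrac12\|g_{j,R}\|_Q^2+(1+\eta^{-1})^2\|T_Q-T_R\|_Q^2.$$
The nodes $Q\in\mathcal S_j$ with a given $R$ are disjoint. Sum over $Q$, apply (6), and absorb the first term on the right. This gives
$$\sum_{R\in\mathcal S_j}\Lambda_j(R)\lesssim\|f\|^2.\tag{11}$$
Since $\sigma_1^2\le\Lambda_j$, this controls the terms of (8) with $Q\in\bigcup_j\mathcal S_j$.

Now let $Q$ be regular, outside $\bigcup_j\mathcal S_j$, with $\sigma_1(Q)>0$. Let $R_j$ be its nearest strict ancestor in $\mathcal S_j$, and write $g_j=g_{j,R_j}$. We show that
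$$\mu(Q)^{1/2}[g_j]_{q,\hat Q}>2\|g_j\|_Q\quad\text{for some }j.\tag{12}$$

Since $\Pi_{j,R_j}$ has rank $j$, we can successively choose an orthonormal basis $a_1,\dots,a_p$ of $\mathbb C^p$ with $a_j\in\operatorname{ran}\Pi_{j,R_j}$. Put
$$v_j=\frac{1_{\hat Q}T_{R_j}a_j}{\sigma_j(Q)}\in\mathcal H_{\hat Q},\qquad v_j'=\frac{T_Qa_j}{\sigma_j(Q)}.$$
Then $\operatorname{vol}_Q(v_1',\dots,v_p')=1$, and $|v_j|\le g_j/\sigma_j(Q)$ pointwise. By (9), $\|g_j\|_Q\le\sqrt{2p}\,\sigma_j(Q)$, and therefore
$$\|v_j\|_Q\le3\sqrt p,\qquad\|v_j'\|_Q\le3\sqrt p,\qquad\|v_j-v_j'\|_Q\le3\eta\sqrt p.$$
Multilinearity of the exterior product gives
$$\operatorname{vol}_Q(v_1,\dots,v_p)\ge1-p\eta(3\sqrt p)^p=\tfrac12.$$
If (12) failed, every maximum in (2) would be at most $2\sqrt{2p}\le3\sqrt p$. The same volume would then be at most $2^{-p}\le\frac14$. This proves (12).

For $j$ as in (12), Hölder's inequality, (9) and (10) give
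$$[g_j]_{q,Q}\le\tfrac12[g_j]_{q,\hat Q},\qquad\sigma_1(Q)\le2\|g_j\|_Q\le\mu(Q)^{1/2}[g_j]_{q,\hat Q}.$$
Group these nodes $Q$ according to the pair $(j,R_j)$. By Lemma 5, the group belonging to $(j,R)$ contributes at most $C_q\Lambda_j(R)$ to (8). Now (11) proves (8).

**Step 3: recovering $f$.** Put $\omega(z)=\prod_{s=1}^p(s+1-z)$. The formula
$$\pi_a(z)=\omega(z)\sum_{s=1}^p\frac{s\,a_s}{s+1-z}$$
defines a linear isomorphism $a\mapsto\pi_a$ from $\mathbb C^p$ onto the polynomials of degree less than $p$. By (7), $T_Qa=(\pi_a/\omega)(G_Q)P_Qf$.

Choose a unit vector $a$ with $\|T_Qa\|=\sigma_1(Q)$. With $c=C_1^{-1}$, factor
$$\pi_a(z)=\alpha\,\theta(z)\prod_{|z_i|<c/2}(z-z_i),\qquad\theta(z)=\prod_{|z_i|\ge c/2}(1-z/z_i).$$
Both products have bounded coefficients, and the coefficient norm of $\pi_a$ is bounded below. Hence $|\alpha|\gtrsim1$, and so $|\theta|\lesssim|\pi_a|$ on $[c,1]$. By the spectral theorem,
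$$\|(\theta/\omega)(G_Q)P_Qf\|\lesssim\sigma_1(Q).$$
The polynomial $\omega-\omega(0)\theta$ has degree at most $p$, has bounded coefficients and vanishes at $0$. It therefore equals $z\pi_{a'}(z)$ with $|a'|\lesssim1$. Dividing by $\omega$ and evaluating at $G_Q$ gives
$$P_Qf=\sum_sa_s'G_Qx_Q^s+\omega(0)(\theta/\omega)(G_Q)P_Qf.$$
Apply $\gamma_Q$ and use (7):
$$\|\gamma_Qf\|\lesssim\sum_s\|\gamma_Qy_Q^s\|+\sigma_1(Q).$$
The theorem follows from (5) and (8). ∎

## 3. Harmonic approximation

Assume (H1)–(H4). In Sections 3 and 4, constants depend only on $C_0,N,q$. We work at scales at most $c_*r_0$, where $c_*$ is small enough that the hypotheses apply to all the fixed dilates used.

The operator $D$ is local. Indeed, suppose $u=0$ on an open set $U$, and put $\phi=\min(1,\operatorname{dist}(\cdot,X\setminus U))$. Then $\phi u=0$, so (H2) gives $|\phi Du|\le C_0|u|$. Hence $Du=0$ a.e. on $U$.

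Let $V(U)$ consist of those $v\in V$ for which both $v$ and $Dv$ vanish a.e. outside $U$. Call $h\in V$ *$A$-harmonic in $U$* if $\langle ADh,Dv\rangle=0$ for all $v\in V(U)$. When $A=I$ we say *harmonic*.

If $h$ is $A$-harmonic in $B(x,r')$ and $r<r'$, then Caccioppoli's inequality holds:
$$\|Dh\|_{B(x,r)}\lesssim(r'-r)^{-1}\|h\|_{B(x,r')}.\tag{13}$$
To see this, take a cutoff $\phi$ that equals $1$ on $B(x,r)$, vanishes outside $B(x,(r+r')/2)$, and has $\operatorname{Lip}\phi\le2/(r'-r)$. Testing with $\phi^2h$ gives
$$\langle AD(\phi h),D(\phi h)\rangle=\langle A[D,\phi]h,D(\phi h)\rangle-\langle ADh,[D,\phi](\phi h)\rangle.$$
If $\kappa$ denotes the right side of (13), it follows that $\|D(\phi h)\|^2\lesssim\kappa(\|D(\phi h)\|+\|\phi Dh\|)$. Since also $\|D(\phi h)-\phi Dh\|\lesssim\kappa$, we obtain (13).

**Lemma 6.** *For a ball $B$ and $0<\varepsilon<1$, there is a subspace $V'\subset V$ of codimension $O(\varepsilon^{-1/3})$ such that*
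$$\|Dh\|_{2B}\le\varepsilon\,\mu(B)^{1/2}[Dh]_{q,4B}$$
*whenever $h\in V'$ is harmonic in $4B$.*

*Proof.* Let $r$ be the radius of $B$, and let $\nu=\log_2C_0$. For $2\le a\le7/2$ and $\delta\le1/(2C_0)$, cover $aB$ by balls $B'$ of radius $\delta r$ with $\delta r$-separated centres in $aB$. There are $O(\delta^{-\nu})$ of them, and the balls $C_0B'$ have bounded overlap. On $\bigcap V_{B'}$, which has codimension $O(\delta^{-\nu})$,
$$\|h\|_{aB}^2\lesssim\delta^2r^2\sum_{B'}\mu(B')[Dh]_{q,C_0B'}^2.\tag{14}$$

Fix an integer $k\ge3\nu$ and let $\delta\le1/(2kC_0)$. Combine (13), (14) with $a=2+(i+\frac12)/k$, and Hölder's inequality. After imposing $O(\delta^{-\nu})$ linear conditions we get
$$\|Dh\|_{(2+i/k)B}\le C\delta\|Dh\|_{(2+(i+1)/k)B}\qquad(0\le i<k).$$
One more application of (13) and (14), with $a=7/2$ and with $1/(2C_0)$ in place of $\delta$, gives $\|Dh\|_{3B}\lesssim\mu(B)^{1/2}[Dh]_{q,4B}$. This costs $O(1)$ further conditions. Now take $\delta$ to be a small multiple of $\varepsilon^{1/k}$. ∎

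For each $t\in2^{\mathbb Z}$ with $t\le c_*r_0$, choose a maximal $t$-separated set $\{x_{t,i}\}_i$ and put $B_{t,i}=B(x_{t,i},6t)$. For $u\in V$ define
$$\beta_{t,i}(u)=t^{-1}\inf\{\|w\|:\ w\in V,\ u-w\text{ is $A$-harmonic in }B_{t,i}\}.$$

**Proposition 7.** $\displaystyle\sum_{t,i}\beta_{t,i}(u)^2\lesssim\|Du\|^2$.

*Proof.* **The trees.** By doubling, the balls $B_{t,i}$ split into boundedly many classes such that, within each class, ratios of radii are powers of $16$ and balls of equal radius $r$ have $12r$-separated centres. It suffices to bound the sum over a finite subfamily $\mathcal B$ of one class.

Let $B\in\mathcal B$ have radius $r$, and let $U_0$ be $B$ or $4B$. Obtain $U_i$ from $U_{i-1}$ by adding every ball $6B'$ that meets $U_{i-1}$, where $B'\in\mathcal B$ has radius $16^{-i}r$. The union $U_\infty$ lies within distance $\frac45 16^{-i}r$ of $U_i$.

If $B'\in\mathcal B$ has radius $16^{-i}r$ with $i\ge1$, then $6B'$ is either contained in $U_i$ or disjoint from it. Hence $5B'$ is either contained in $U_\infty$ or disjoint from it. The two choices of $U_0$ give sets $Q_B$ and $\hat Q_B$ with
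$$B\subset Q_B\subset2B,\qquad4B\subset\hat Q_B\subset5B.$$

Assign them the sizes $\ell(Q_B)=r$ and $\ell(\hat Q_B)=4r$. Sets of equal size are disjoint, and a set of smaller size is contained in or disjoint from any set of larger size. These labelled sets thus form finitely many trees with disjoint roots, and $\hat Q_B$ is the parent of $Q_B$.

**The spaces.** For a node $Q$, (H3) shows that $D$ maps $V(Q)$ isomorphically onto a closed subspace $Z_Q$ of $L^2(Q;F)$. Let $Y_Q$ be the closure of $1_QDV$, and put
$$\mathcal H_Q=Y_Q\ominus Z_Q.$$
If $Q\preceq R$, then $1_QY_R\subset Y_Q$ and $Z_Q\subset Z_R$. Hence $1_Q\mathcal H_R\subset\mathcal H_Q$.

For $f\in L^2(X;F)$, the Lax–Milgram lemma gives a unique $S_Qf\in V(Q)$ with
$$\langle ADS_Qf,Dv\rangle=\langle Af,Dv\rangle\qquad(v\in V(Q)).$$
It satisfies $\|DS_Qf\|+\ell(Q)^{-1}\|S_Qf\|\lesssim\|f\|_Q$, and $S_QDv=v$ for $v\in V(Q)$. Let $S_Q^0$ be the same operator for $A=I$. Then $DS_Q^0$ is the orthogonal projection onto $Z_Q$.

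Define $\gamma_Q=\ell(Q)^{-1}S_QP_Q$. These operators are uniformly bounded. If $1_Qf\in Y_Q$, then $P_Qf=1_Qf-DS_Q^0f$, so
$$\gamma_Qf=\ell(Q)^{-1}(S_Qf-S_Q^0f).\tag{15}$$

**The self-adjoint estimate.** For every $f$,
$$\sum_Q\ell(Q)^{-2}\|S_Q^0f\|^2\lesssim\|f\|^2.\tag{16}$$
Indeed, put $d_Q=S_Q^0f-\sum_{Q'}S_{Q'}^0f\in V(Q)$, where $Q'$ runs over the children of $Q$. Then $Dd_Q$ is the projection of $f$ onto $Z_Q\ominus\bigoplus Z_{Q'}$. These spaces are mutually orthogonal, so $\sum_Q\|Dd_Q\|^2\le\|f\|^2$. Since $S_R^0f=\sum_{Q\preceq R}d_Q$, disjointness and (H3) give
$$\Big(\sum_{\ell(R)=\ell}\ell^{-2}\|S_R^0f\|^2\Big)^{1/2}\lesssim\sum_{i\ge0}4^{-i}\Big(\sum_{\ell(Q)=4^{-i}\ell}\|Dd_Q\|^2\Big)^{1/2}.$$
Young's convolution inequality proves (16).

**The testing condition.** For $e\in\mathcal H_R$, put $b=e-DS_Re\in Y_R$. Then $P_Rb=e$ and $\|b\|\lesssim\|e\|$. For $Q\preceq R$ we have $S_Qb=0$, because $V(Q)\subset V(R)$. So (15) gives $\gamma_Qb=-\ell(Q)^{-1}S_Q^0b$, and (16) proves (3).

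**Regularity.** Let $Q=Q_B$. The fields $P_{\hat Q}Dv=1_{\hat Q}D(v-S^0_{\hat Q}Dv)$, $v\in V$, are dense in $\mathcal H_{\hat Q}$. It therefore suffices to check (2) for $v_j=1_{\hat Q}Dh_j$ with $h_j$ harmonic in $4B$. By homogeneity, we need only show that the volume is at most $(6\sqrt p)^{-p}$ when every maximum in (2) is at most $1$.

In that case the map $a\mapsto1_Q\sum a_jv_j$ has norm at most $\sqrt p$. By Lemma 6 and doubling, its norm is at most $(6p)^{-2}\sqrt p$ on a subspace of $\mathbb C^p$ of codimension at most $Cp^{2/3}$. Fix $p$ so large that $Cp^{2/3}\le p/2$. The product of the singular values is then at most
$$p^{p/2}(6p)^{-p}=(6\sqrt p)^{-p}.$$
Thus every $Q_B$ is regular.

**Conclusion.** Apply Theorem 4 on each tree with $f=Du$. Together with (15) and (16), it gives
$$\sum_{B\in\mathcal B}\ell(Q_B)^{-2}\|S_{Q_B}Du\|^2\lesssim\|Du\|^2.$$
Since $u-S_{Q_B}Du$ is $A$-harmonic in $B$, the proposition follows. ∎

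## 4. Proof of Theorem 1

Fix $u\in V$ and a dyadic $t\le c_*r_0$, and drop $t$ from the indices. Choose $w_i\in V$ such that $u-w_i$ is $A$-harmonic in $B_i$ and
$$\varepsilon^2:=t^{-2}\sum_i\|w_i\|^2<\infty.$$
Let $\{\phi_i\}$ be a partition of unity with $\operatorname{Lip}\phi_i\lesssim1/t$ and $\phi_i=0$ outside $B(x_i,3t/2)$.

Let $\varphi\in\operatorname{dom}L^*$ and put $e_i=[D,\phi_i]\varphi$. By bounded overlap, $\sum\phi_i\varphi=\varphi$ in the graph norm of $D$. Hence $\sum e_i=0$. Harmonicity gives
$$\begin{aligned}\langle ADu,D\varphi\rangle&=\sum_i\langle ADw_i,D(\phi_i\varphi)\rangle\\&=\sum_i\langle\phi_iw_i,L^*\varphi\rangle-\sum_i\langle A[D,\phi_i]w_i,D\varphi\rangle+\sum_i\langle ADw_i,e_i\rangle.\end{aligned}$$
The first two sums are $O(\varepsilon t\|L^*\varphi\|)$ and $O(\varepsilon\|D\varphi\|)$.

The integrands in the third sum are absolutely summable in $L^1$, by (13) applied to $u-w_i$. Partition $X$ into Borel sets $U_j\subset B(x_j,t)$. On $U_j$ we may replace $w_i$ by $w_i-w_j$, because $\sum e_i=0$. Only indices with $d(x_i,x_j)<3t$ contribute there. For these, $w_i-w_j$ is $A$-harmonic in $B(x_j,3t)$, so (13) gives
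$$\|D(w_i-w_j)\|_{U_j}\lesssim t^{-1}(\|w_i\|+\|w_j\|).$$
The third sum is therefore $O(\varepsilon t^{-1}\|\varphi\|)$. Altogether,
$$|\langle u,L^*\varphi\rangle|\lesssim\varepsilon\big(t\|L^*\varphi\|+\|D\varphi\|+t^{-1}\|\varphi\|\big).$$

Take $\varphi=\tau(1+\tau^2L^*)^{-1}g$ with $g\in H$ and $t/2\le\tau\le t$. By accretivity, the bracket is $O(\|g\|)$. Taking the infimum over the $w_i$ yields
$$\|\tau L(1+\tau^2L)^{-1}u\|^2\lesssim\sum_i\beta_{t,i}(u)^2.$$
For $\tau\ge c_*r_0/2$, bound the left side by $4\|u\|^2/\tau^2$. Proposition 7 then gives
$$\int_0^\infty\|\tau L(1+\tau^2L)^{-1}u\|^2\,\frac{d\tau}\tau\lesssim\|Du\|^2+r_0^{-2}\|u\|^2.\tag{17}$$

For any m-accretive $L$ and $u\in\operatorname{dom}L^{1/2}$, the integral in (17) is comparable to $\|L^{1/2}u\|^2$, with absolute constants. This is McIntosh's quadratic estimate; see [Ha, Chapter 7]. Since $\operatorname{dom}L$ is dense in $V$ and $L^{1/2}$ is closed, we obtain $V\subset\operatorname{dom}L^{1/2}$ and
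$$\|L^{1/2}u\|\lesssim\|Du\|+r_0^{-1}\|u\|.$$
The same holds for $L^*$, which corresponds to $A^*$. Thus, for $u\in\operatorname{dom}L$,
$$\|Du\|^2\lesssim|\langle L^{1/2}u,L^{*1/2}u\rangle|\lesssim\|L^{1/2}u\|\big(\|Du\|+r_0^{-1}\|u\|\big).$$
This gives the reverse inequality in (1). As $\operatorname{dom}L$ is a core for $L^{1/2}$ and $D$ is closed, $\operatorname{dom}L^{1/2}\subset V$. ∎

## 5. Proof of Theorem 2

We extend sections by zero and trivialise bundles by measurable orthonormal frames. Hypothesis (H2) is the product rule. It suffices to check the other hypotheses at radii below a fixed small multiple of $r_0$.

### Cases (a), (b) and (c)

Case (a) is contained in (b). In (b) and (c), the ambient space is connected, (H1) holds, and for some $q<2$ Lipschitz functions satisfy
$$[f-f_B]_{2,B}\lesssim r[\nabla f]_{q,CB}.$$
In (b) this follows from Bishop–Gromov comparison, Buser's $L^1$ Poincaré inequality [Bu] and the Sobolev–Poincaré theorem of [HK]. In (c), the theorem of Keith and Zhong [KZ] first gives a $(1,q)$-Poincaré inequality for some $q<2$, and then [HK] applies.

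In both cases $|\nabla|u||\lesssim|Du|$ on the defining core. For a metric connection this is Kato's inequality. Passing to the closure gives
$$\big[\,|u|-|u|_B\big]_{2,B}\lesssim r[Du]_{q,CB}\qquad(u\in V).\tag{18}$$
By connectedness, $3B\setminus B$ contains a ball of radius $r$. If $u$ vanishes outside $B$, it therefore vanishes on a fixed proportion of $3B$. Applying (18) on $3B$ proves (H3).

We prove (H4) with $N=m$, where $m=1$ in case (c). Suppose that the inequality $[u]_{2,B}\le\varepsilon^{-1}r[Du]_{q,CB}$ fails on every subspace of codimension at most $m$. We can then successively choose $u_0,\dots,u_m\in V$, orthonormal in $L^2(B,\mu/\mu(B))$, with $r[Du_i]_{q,CB}\le\varepsilon$.

Let $u=u_i+\zeta u_j$ with $\zeta^4=1$. By (18), $|u|^2$ differs from its mean by $O(\varepsilon)$ in normalised $L^1(B)$. Polarisation gives
$$\big[(u_i,u_j)_{\mathbb C^m}-\delta_{ij}\big]_{1,B}\lesssim\varepsilon.$$
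If $\varepsilon$ is small in terms of $m$ and the constant in (18), the vectors $u_0(x),\dots,u_m(x)\in\mathbb C^m$ have an invertible Gram matrix at some point $x$. This is impossible, so (H4) holds.

### Case (d)

On any space satisfying (H1), put
$$I_rg(x)=\sum_{i\ge0}2^{-i}r\,[g]_{1,B(x,2^{-i}r)}.$$
Let $\nu$ be a doubling exponent, and choose $q\in[1,2)$ with $\nu(1/q-1/2)<1$. Let $B$ have radius $r$. In normalised norms, the $i$-th averaging operator maps $L^q(2B)$ to $L^q(B)$ with norm $O(1)$, and to $L^\infty(B)$ with norm $O(2^{i\nu/q})$. Interpolating and summing gives
$$[I_rg]_{2,B}\lesssim r[g]_{q,2B}.\tag{19}$$

Now take $X=\mathbb R^n$. For $x\in\Omega$, let $U(x,r)=B(\gamma_x(r),cr/2)$ and $t_i=(1+c/4)^{-i}r$. Both $U(x,t_i)$ and $U(x,t_{i+1})$ lie in
$$B(\gamma_x(t_i),ct_i)\subset B(x,2t_i)\setminus\Gamma.$$
Telescoping the Euclidean Poincaré inequality gives, for a.e. $x\in\Omega$,
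$$|u(x)-u_{U(x,r)}|\lesssim I_{2r}(Du)(x).$$

For $x\in B\cap\Omega$, the ball $U(x,r)\subset3B$ contains a cube of a fixed grid of side $cr/(4\sqrt n)$. Define $V_B$ by requiring mean zero on each of the boundedly many grid cubes in $3B$. For $u\in V_B$, the Poincaré inequality on $U(x,r)$ bounds $|u_{U(x,r)}|$ by $CI_{2r}(Du)(x)$. Hence $|u|\lesssim I_{2r}(Du)$ on $B$, and (19) gives (H4).

If $u$ vanishes outside $B$, then it vanishes on at least half of $U(x,4r/c)$. The same argument gives $|u|\lesssim I_{8r/c}(Du)$, and hence (H3).

### Case (e)

Let $n=\dim M$. Choose a positive continuous function $\rho$ that equals $R(t)^{(n-1)/2}$ for $t\le1/2$ on each end. Take $X=M$ with its Riemannian distance, and put $d\mu=\rho^{-2}d\mathrm{vol}$. On the ends, $d\mu\simeq dt\,dy$. The unitary map $u\mapsto\rho u$ from $L^2(M)$ to $L^2(\mu)$ transforms $\nabla$ into the operator $D(\rho u)=\rho\nabla u$. We verify the hypotheses for this operator.

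On a compact part, small balls are uniformly Euclidean or half-Euclidean, and the hypotheses are standard. For $x=(t,y)$ with $t\le1/4$ and for small $s$, put
$$\delta=\frac s{R(t)+s},\qquad U(x,s)=(t,t+s)\times B_Y(y,\delta).$$
Since $R$ is Lipschitz, $R\lesssim R(t)+s$ on $U(x,s)$. Hence $U(x,s)\subset B(x,Cs)$. Moreover,
$$\mu(B(x,s))\simeq s\delta^{n-1}\simeq\mu(U(x,s)).$$
For the upper bound on $\mu(B(x,s))$, note that $R\simeq R(t)$ on the ball if $s/R(t)$ is small, while $\delta\simeq1$ otherwise. This proves (H1).

The Poincaré inequality on the product $U=U(x,s)$ gives
$$[u-u_U]_{1,U}\lesssim s[\partial_tu]_{1,U}+\delta[\nabla_Yu]_{1,U}\lesssim s[\nabla u]_{1,U}.$$
Since $R$ is nondecreasing, $\rho\ge\rho(x)$ on $U$. Telescoping therefore gives, for a.e. $x$,
$$\rho(x)|u(x)-u_{U(x,r)}|\lesssim I_{Cr}(\rho\nabla u)(x).$$

As $x$ ranges over a ball $B$ of radius $r$, the quantity $R(t)+r$ varies by a bounded factor. So each $U(x,r)$ contains one of boundedly many fixed product sets of comparable measure. Requiring $u$ to have mean zero on these sets gives $\rho|u|\lesssim I_{Cr}(\rho\nabla u)$ on $B$, as in (d). Then (19) proves (H4). A function vanishing outside $B$ vanishes on half of $U(x,C'r)$ for a large constant $C'$, which proves (H3) in the same way. ∎

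## 6. Proof of Theorem 3

For a closed accretive sectorial form $\mathfrak a$ with operator $L$, let $K(\mathfrak a)\in[0,\infty]$ be the best constant in
$$\int_0^\infty\|u-(1+t^2L)^{-1}u\|^2\,\frac{dt}{t^3}\le K\operatorname{Re}\mathfrak a(u,u),\qquad u\in\operatorname{dom}\mathfrak a.\tag{20}$$
The integral is the one in (17). The constant $K$ is unchanged if the form or the inner product is multiplied by a positive number. If increasing finite-dimensional spaces $V_k$ have dense union in the form domain, then convergence of Galerkin approximations and Fatou's lemma give
$$K(\mathfrak a)\le\sup_kK(\mathfrak a|_{V_k}).\tag{21}$$

**Matrices.** McIntosh [Mc] constructed a closed form on a separable Hilbert space with $|\operatorname{Im}\mathfrak a|\le\tau\operatorname{Re}\mathfrak a$ for some $\tau>0$ and with $\operatorname{dom}L^{1/2}\ne\operatorname{dom}L^{*1/2}$. By the argument following (17), $K(\mathfrak a)$ or $K(\mathfrak a^*)$ is infinite. By (21), $K$ is unbounded on matrices $S+iT$ with $S,T$ Hermitian and $-\tau S\le T\le\tau S$.

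Passing to $S\oplus\bar S$ and $T\oplus\bar T$ and changing basis, we may take $S,T$ real symmetric. Diagonalising the two nonnegative matrices $S\pm T/\tau$ separately, we can write
$$S+iT=\sum_kc_k\,\xi_k\xi_k^{\mathsf T},\qquad c_k\in(1\pm i\tau)[0,\infty),$$
with real unit vectors $\xi_k$.

**Graphs.** Let $\mathcal R_k$ be the reflection in $\xi_k^\perp$. On $L^2$ of the unit ball consider the bounded form
$$\mathfrak b(u,v)=\tfrac14\sum_kc_k\langle u-u\circ\mathcal R_k,\ v-v\circ\mathcal R_k\rangle.$$
Its operator preserves the linear functions and acts on them as $S+iT$. Hence $K(\mathfrak b)\ge K(S+iT)$. Apply (21) to step functions on a generating sequence of nested partitions into sets of equal measure. It follows that $K$ is unbounded on the forms
$$\mathfrak g(v,w)=\sum_{i<j}c_{ij}(1+\mathrm ib_{ij})(v_i-v_j)\overline{(w_i-w_j)},\qquad c_{ij}\ge0,\quad|b_{ij}|\le\tau,$$
on the spaces $\mathbb C^n$.

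**Domains.** Fix such a form $\mathfrak g$. In $\mathbb R^3$ choose $n$ bounded Lipschitz domains ("rooms") of volume one with disjoint closures. Arrange them so that each pair is joined by a unit segment meeting flat faces perpendicularly. The segments are to be disjoint and otherwise to avoid the closed rooms.

Thicken the segment for the pair $(i,j)$ to a square tube with cross-sectional area $c_{ij}\varepsilon^2$, omitting it if $c_{ij}=0$. Call the resulting open set $\Omega_\varepsilon$. Put $b=b_{ij}$ on that tube and $b=0$ on the rooms. On $H^1(\Omega_\varepsilon)$ let
$$\mathfrak a_\varepsilon(u,\psi)=\varepsilon^{-2}\int(1+\mathrm ib)\nabla u\cdot\overline{\nabla\psi}.$$

For $v\in\mathbb C^n$, let $Jv$ equal $v_i$ on room $i$ and be affine along the tubes. Then $\mathfrak a_\varepsilon(Jv,Jv)=\mathfrak g(v,v)$.

Let $m(\psi)$ be the vector of means of $\psi$ over the rooms. The trace maps $H^1$ of a room into $L^4$ of its boundary. So the mean of $\psi$ over the mouth of a tube differs from its mean over the adjacent room by $O(\varepsilon^{-1/2}\|\nabla\psi\|)$. Consequently, for fixed $v$,
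$$\mathfrak a_\varepsilon(Jv,\psi)=\mathfrak g(v,m(\psi))+O(\varepsilon^{-1/2}\|\nabla\psi\|),\qquad\langle Jv,\psi\rangle=\langle v,m(\psi)\rangle+O(\varepsilon\|\psi\|).$$
For fixed $f\in\mathbb C^n$ and $t>0$, put
$$e=(1+t^2L_\varepsilon)^{-1}Jf-J(1+t^2L_{\mathfrak g})^{-1}f.$$
Testing the equation for $e$ with $e$ itself gives
$$\|e\|^2+t^2\varepsilon^{-2}\|\nabla e\|^2\lesssim\varepsilon\|e\|+\varepsilon^{-1/2}\|\nabla e\|.$$
Hence $\|e\|\to0$ as $\varepsilon\to0$. By Fatou's lemma, $K(\mathfrak g)\le\liminf_{\varepsilon\to0}K(\mathfrak a_\varepsilon)$.

We thus obtain bounded open sets $\Omega_k$, coefficients $|b_k|\le\tau$, and functions $u_k\in H^1(\Omega_k)$ that violate (20) with $K=k$ for the Neumann form. Dilations preserve this property. Shrink and translate the sets so that $\|u_k\|\le\|\nabla u_k\|$ and their closures are disjoint and lie in one ball. Let $\Omega$ be their union, with $b=b_k$ on $\Omega_k$.

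If $H^1(\Omega)\subset\operatorname{dom}L^{1/2}$, the closed graph theorem gives $\|L^{1/2}u_k\|\lesssim\|\nabla u_k\|$ uniformly in $k$. By the quadratic estimate, this contradicts the choice of $u_k$. ∎
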